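\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\K}{{\cal K}}
\newcommand{\F}{{\cal F}}
\newcommand{\U}{{\cal U}}
\newcommand{\Nil}{{\cal N}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\R}{{\rm R}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Short Distance Expansions for Ising Correlations in a Magnetic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that at or below $T_c$, and in any magnetic field $h\ge0$, each spin correlation of the scaled two dimensional Ising model is given at short distances by a convergent series in powers of the distance and its logarithm. The series has the form predicted by conformal perturbation theory. For the even correlations its first term is the Luther-Peschel formula.
\end{abstract}

\section{Introduction}

The subject of this paper is the scaled Ising model with both of its relevant parameters present: the mass $m\ge0$, which measures $T_c-T$, and a magnetic field $h\ge0$. We will show that the short distance expansion of every spin correlation exists to all orders and converges, up to a fixed fraction of the length $1/\max(m,h^{8/15})$ (Theorem \ref{main}).

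Our starting point is a theorem of Palmer \cite{Pa} for $h=0$. For distinct points $a=(a_1,\dots,a_N)$ in ${\bf C}$ put
\[
\Pi_q(a)=\sum_{\epsilon_1+\dots+\epsilon_N=q}\ \prod_{i<j}|a_i-a_j|^{2\epsilon_i\epsilon_j},\qquad \epsilon_j=\pm\tfrac12 .
\]
Palmer proved that for even $N$ the scaling function from below $T_c$ obeys the Luther-Peschel formula,
\begin{equation}\label{LP}
\lim_{m\to0}d_a\log\tau_-(ma)=\tfrac12\, d_a\log\Pi_0(a),
\end{equation}
and he gave the analogue for odd $N$. More detail is classical for two points \cite{WMTB,Tr}. The critical correlations have since been obtained from the lattice \cite{CHI}, and the massive ones in domains and on isoradial graphs \cite{Park,CIM}. In bounded domains they are analytic in the mass \cite{PVW}. All of this work has $h=0$, where the model is a free fermion.

For $m=0$ and $h>0$ the scaling limit was constructed in \cite{CGN}. The best published short distance result that we know of in a field is the leading term of its two point function \cite[Theorem 2]{CJN}. In physics one uses a complete expansion, with perturbative coefficients multiplying non-perturbative vacuum expectation values \cite{Za,GM,CGM}. It is this expansion that we justify and sum.

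We now list the known facts on which we rely. Write $\tau(a)=\tau(a;m)=(\bar\sigma m^{1/8})^N\tau_-(ma)$. This is the limit of the plus state lattice correlations, each spin being rescaled by a factor independent of $m$. It is positive, smooth, symmetric and Euclidean invariant. It clusters: $\tau(a,y)/\tau(0)^{k}\to\tau(a)$ when the $k$ points of $y$ recede to infinity and from each other \cite{PT,Pb}. The difference $\tau(0,z)-\tau(0)^2$ decays exponentially, and we choose the constant $\bar\sigma$ so that \cite{WMTB,Tr}
\begin{equation}\label{two}
\tau(0,r)=r^{-1/4}\left(1-\tfrac12 mr\log r+O(r)\right),\qquad r\to0 .
\end{equation}

The other facts concern solutions $w=(w^{(1)},w^{(2)})$ of the Dirac equation
\[
2\bar\partial w^{(1)}=mw^{(2)},\qquad 2\partial w^{(2)}=mw^{(1)},
\]
which change sign around finitely many branch points. The conjugation $w^*=(\bar w^{(2)},\bar w^{(1)})$ preserves solutions. Near a branch point $b$, with $z-b=se^{i\theta}$, a solution has an expansion $\sum_{n\in{\bf Z}}c_nw_n+c_n^*w_n^*$, where
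\[
w_n=\left(e^{i(n-\frac12)\theta}I_{n-\frac12}(ms),\ e^{i(n+\frac12)\theta}I_{n+\frac12}(ms)\right).
\]
Call it {\em admissible} at $b$ if $c_n=c_n^*=0$ for $n<0$ and $c_0=c_0^*$. The inhomogeneous equation, with a smooth source $f$ of compact support away from the branch points, has exactly one $L^2$ solution admissible at all of them. Its norm is at most $\|f\|_2/m$ \cite{P0,Pa}.

Let $Y_0$ be the $L^2$ solution branched at $a$ which is admissible except at one point $b\in a$, where $Y_0-w_0$ is admissible. The formula of Sato, Miwa and Jimbo \cite{SMJ,PT} is
\begin{equation}\label{smj}
\partial_b\log\tau(a)=\tfrac m2\,c_1(Y_0).
\end{equation}
(In \cite{Pa} it is written for ${\cal W}=-iY_0$ and printed with the opposite sign. The sign above is the one consistent with (\ref{two}). Indeed, for two points and $m\to0$, $Y_0^{(1)}$ is a multiple of $((z-b)(z-b'))^{-1/2}$, and (\ref{smj}) gives $-1/(8(b-b'))$.)

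Next we turn on the field. For a bounded function $\eta\ge0$ of compact support define
\[
Z(a|\eta)=\sum_{k\ge0}\frac1{k!}\int\tau(a,y_1,\dots,y_k)\prod_j\eta(y_j)\,d^2y_j,\qquad
G(a|\eta)=\frac{Z(a|\eta)}{Z(\emptyset|\eta)} .
\]
These are the correlations for the weight $\exp\int\eta\sigma$. For $m=0$ we use the limit of $\tau$ as $m\downarrow0$. By Lemma \ref{ineq} below the series converge and $G(a|\eta)$ increases with $\eta$, so we may put
\[
G(a;m,h)=\lim_{\Lambda\uparrow{\bf C}}G(a|h1_\Lambda).
\]
This is translation invariant, equals $\tau$ when $h=0$, and satisfies
\[
G(sa;m,h)=s^{-N/8}G(a;sm,s^{15/8}h).
\]
The normalizations in our main result therefore cost no generality.

\begin{theorem}[Convergent Short Distance Expansion]\label{main}
There is an absolute constant $\rho>0$ with the following property. Let $m,h\in[0,1]$, and let $a_1,\dots,a_N$ be distinct points of the open unit disk.

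{\bf 1.} There are polynomials $P_p$ of degree at most $p$ such that
\begin{equation}\label{series}
r^{N/8}G(ra;m,h)=\sum_{p=0,\frac18,\frac28,\dots}r^pP_p(\log r),\qquad 0<r<\rho,
\end{equation}
and the series converges absolutely.

{\bf 2.} Let $\alpha$ label a basis of states of the Ising conformal field theory, with dimensions $\Delta_\alpha\in{\bf N}\cup(\frac18+{\bf N})$. Then $P_p$ is a finite sum
\[
P_p(L)=\sum_{\Delta_\alpha+j+\frac{15}8k=p}\langle O_\alpha\rangle\,m^jh^k\,C_{\alpha jk}(a,L).
\]
The numbers $\langle O_\alpha\rangle$ depend only on $(m,h)$, and the $C_{\alpha jk}$ do not depend on $(m,h)$. A term occurs only if $N+k$ is even and $\Delta_\alpha\in{\bf N}$, or $N+k$ is odd and $\Delta_\alpha\notin{\bf N}$.

{\bf 3.} There are functions ${\cal E}(m,h)$ and $c(a)$ such that for even $N$ the sum (\ref{series}) is
\[
\sqrt{2^{-\frac N2}\Pi_0(a)}\left[1+r\left(({\cal E}-m\log r)\frac{\Pi_1(a)}{\Pi_0(a)}+mc(a)\right)+O(r^2\log^2r)\right].
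\]
For odd $N$ it is
\[
r^{1/8}\,G(0;m,h)\sqrt{2^{-\frac{N-1}2}\Pi_{1/2}(a)}+O(r^{9/8}).
\]
\end{theorem}

We do not treat $T>T_c$, where the positivity used in Lemma \ref{apriori} is lost. We also do not evaluate the $\langle O_\alpha\rangle$, or decide whether (\ref{series}) converges for large $r$.

The idea is to view $G$ as a matrix element of a radial evolution equation in Hilbert space, with a regular singular point at $r=0$, and to sum its Frobenius series. Every exponent is resonant, so we need a bound on the spin operator that is uniform in the energy. This is proved in Section 2. Section 3 removes the mass by a change of basis. Section 4 bounds the state produced on a circle by any number of exterior spins. Section 5 writes $\tau$ as a product of operators, and Section 6 adds the field. Sections 7 and 8 complete the proof.

\section{The Spin Operator for $m=0$}

Let $\K=L^2((0,2\pi),d\theta/2\pi)\otimes{\bf C}^2$, with the bilinear form and conjugation
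\[
(f,g)=\frac1{2\pi}\int_0^{2\pi}(f_1g_1-f_2g_2)\,d\theta,\qquad Jf=(\bar f_1,-\bar f_2).
\]
We expand in the functions $e^{in\theta}$, with $n\in{\bf Z}+\frac12$ (the sector NS) or $n\in{\bf Z}$ (the sector R). Let $D$ act as ${\rm diag}(n,-n)$ on the $n$th coefficient. Let $\K^+$ be the positive spectral subspace of $D$, enlarged in R by the constant $(1,1)$, and let $\K^-=J\K^+$. Write $\langle t\rangle=(1+t^2)^{1/2}$. In both sectors $\|f\|_{1/4}=\|\langle D\rangle^{1/4}f\|$ is equivalent to the Sobolev norm of order $\frac14$ on the interval, because $\frac14<\frac12$.

Each sector has a Fock space $\F=\bigwedge\K^-$ with vacuum $\Omega$, and operators $\psi(f)$ linear in $f$, with
\[
\{\psi(f),\psi(g)\}=(f,g),\qquad\psi(f)^*=\psi(Jf),\qquad\psi(\K^+)\Omega=0 .
\]
In particular $\|\psi(f)\|\le\|f\|$. Define $H$ by $[H,\psi(f)]=-\psi(Df)$, $H\Omega_\NS=0$ and $H\Omega_\R=\frac18\Omega_\R$. A {\em finite} vector is a finite sum of eigenvectors of $H$, or of $D$. The sum of the even parts of $\F_\NS$ and $\F_\R$ is the state space of the Ising conformal field theory.

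For real $s$ put $\|\xi\|_{\pm,s}=\|\langle H-s\rangle^{\pm1/4}\xi\|$. The corresponding spaces $\F^\pm$ do not depend on $s$. For $X:\F^+\to\F^-$ let $\tn X$ be the supremum over $s$ of its norms from $\|\cdot\|_{+,s}$ to $\|\cdot\|_{-,s}$.

\begin{lemma}\label{fermi}
$\|\psi(f)\xi\|_{\pm,s}\le C\|f\|_{1/4}\|\xi\|_{\pm,s}$, with $C$ independent of $s$.
\end{lemma}

\emph{Proof}. With $T_t=e^{it(H-s)}-1$, the square $\|\xi\|_{+,s}^2$ is comparable to $\|\xi\|^2+\int_0^1\|T_t\xi\|^2t^{-3/2}dt$. The plus case now follows from
\[
T_t\psi(f)=\psi(e^{-itD}f)T_t+\psi(e^{-itD}f-f).
\]
The minus case is its dual. QED

\begin{theorem}\label{spin}
There is an even map $\Sigma:\F^+_\NS\to\F^-_\R$ with $\langle\Omega_\R,\Sigma\Omega_\NS\rangle=1$ such that:

{\bf 1.} $\tn\Sigma<\infty$.

{\bf 2.} $\psi(f)\Sigma=\Sigma\psi(f)$ whenever $\|f\|_{1/4}<\infty$.

{\bf 3.} As $t\downarrow0$, the forms $t^{1/4}\Sigma^*e^{-tH}\Sigma$ are bounded on $\F_\NS^+$ and converge weakly to the identity.
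\end{theorem}

\emph{Proof}. We use the familiar device of folding two real fermions into one chiral complex fermion. Put $f^\pm(\theta)=(f_1(\theta)\pm f_2(2\pi-\theta))/\sqrt2$. Then $(f,g)=\frac1{2\pi}\int(f^+g^-+f^-g^+)$, and $D$ acts on both $f^\pm$ as $-i\partial_\theta$.

Let ${\cal B}$ be the Fock space of oscillators with $[J_k,J_l]=k\delta_{k+l,0}$, with vacuum $\omega$ and energy $H_{\cal B}$. Put
\[
E_\gamma(\theta)=\exp\Big(\gamma\sum_{k>0}\frac{J_{-k}}ke^{ik\theta}\Big)\exp\Big(-\gamma\sum_{k>0}\frac{J_k}ke^{-ik\theta}\Big).
\]
By the boson-fermion correspondence \cite{Kac}, $\F$ is a sum of copies of ${\cal B}$ labelled by a charge $q$, where $q\in{\bf Z}$ in NS and $q\in{\bf Z}+\frac12$ in R. We have $H=\frac12q^2+H_{\cal B}$, and the two vacua are $\omega$ with $q=0$ and $q=\frac12$. Also $\psi(f)=\frac1{2\pi}\int(f^+\chi_++f^-\chi_-)$, where $\chi_\pm(\theta)$ takes charge $q$ to $q\pm1$ and acts there as $e^{i(\frac12\pm q)\theta}E_{\pm1}(\theta)$.

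Define $\Sigma$ to take charge $q$ to $q+\frac12$ and to act there as $i^qE_{1/2}(0)$. This map is even and correctly normalized.

The bound $\|E_\gamma(g)\|\le\|g\|_2$ for $E_\gamma(g)=\frac1{2\pi}\int gE_\gamma$ and $|\gamma|\le1$ is known. It is obtained by compressing a fermion \cite{Re,CS}. We use the same idea with a localized vector. The field $E_{1/2}\otimes E_{\sqrt3/2}$ is unitarily equivalent to $E_1\otimes1$, so it obeys this bound. For $0<\delta\le1$ take its matrix element in the second factor between $\omega$ and $\omega_\delta=e^{-\delta H_{\cal B}}E_{\sqrt3/2}(0)\omega$. Since
\[
\langle\omega_\delta,E_{\sqrt3/2}(\theta)\omega\rangle=(1-e^{-\delta+i\theta})^{-3/4},\qquad\|\omega_\delta\|^2=(1-e^{-2\delta})^{-3/4},
\]
we find
\[
\|E_{1/2}(g)\|\le C\delta^{-3/8}\|(1-e^{-\delta+i\theta})^{3/4}g\|_2 .
\]

Let $P,P'$ be spectral projections of $H$ for any two intervals of length at most $1/\delta$. On each charge, $P\Sigma P'$ involves only the Fourier modes of $E_{1/2}$ in an interval of length $2/\delta$. So we may replace $E_{1/2}(0)$ by $E_{1/2}(g)$, with $g$ a de la Vall\'ee Poussin kernel times an exponential. Then $|g|\le C\delta(\delta+|\theta|)^{-2}$ for $|\theta|\le\pi$, and therefore $\|P\Sigma P'\|\le C\delta^{-1/8}$. The position of the intervals plays no role. If $P_j$ projects on $2^j\le\langle H-s\rangle<2^{j+1}$, it follows that
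\begin{equation}\label{block}
\|P_j\Sigma P_k\|\le C\,2^{\max(j,k)/8}.
\end{equation}
This is summable against $2^{-(j+k)/4}$, which proves part 1.

For part 2, normal ordering $E_{\pm1}(\theta)E_{1/2}(0)$ produces the factor $(1-e^{-i\theta})^{\pm1/2}$, and the opposite order produces $(1-e^{i\theta})^{\pm1/2}$. On $(0,2\pi)$ their ratio is $(ie^{-i\theta/2})^{\pm1}$. This cancels the ratio of the charge dependent factors. Hence $\chi_\pm(\theta)\Sigma$ and $\Sigma\chi_\pm(\theta)$ have the same matrix elements between finite vectors. These are functions in $L^{4/3}$, and $\|f\|_{L^4}\le C\|f\|_{1/4}$. Lemma \ref{fermi} and density finish the proof of part 2.

Finally, (\ref{block}) with $s=0$ gives $\|P_j\Sigma\xi\|\le C2^{j/8}\|\xi\|_{+,0}$. Hence $\|e^{-tH/2}\Sigma\xi\|^2\le Ct^{-1/4}\|\xi\|_{+,0}^2$ for $t\le1$. Between finite vectors, $\Sigma^*e^{-tH}\Sigma$ is $(1-e^{-t})^{-1/4}$ times a normal ordered product which tends to the identity. This proves part 3. QED

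\section{Removing the Mass}

Represent a solution $w$ on the circle $z=re^{i\theta}$ by $u(r)=(z^{1/2}w^{(1)},\bar z^{1/2}w^{(2)})\in\K$. We use the sector NS if $w$ is single valued there, and R otherwise. For two solutions,
\[
(u,u')=\frac1{2\pi i}\oint w^{(1)}w'^{(1)}dz+w^{(2)}w'^{(2)}d\bar z,
\]
and the form being integrated is closed. With $x=mr$, the Fourier coefficients of $u$ satisfy
\[
r\partial_ru_n=\begin{pmatrix}n&x\\x&-n\end{pmatrix}u_n .
\]
A fundamental matrix is $M_n(x)\,{\rm diag}(r^n,r^{-n})$. Here, for $n>0$ and $\nu=n+\frac12$,
\[
M_n=\begin{pmatrix}I_{\nu-1}(x)&-K_{\nu-1}(x)\\I_\nu(x)&K_\nu(x)\end{pmatrix}
\begin{pmatrix}\Gamma(\nu)(x/2)^{1-\nu}&0\\0&2(x/2)^\nu/\Gamma(\nu)\end{pmatrix}.
\]
Also $M_{-n}=\sigma_1M_n\sigma_1$ and $M_0=e^{x\sigma_1}$, where $\sigma_1$ interchanges the components.

Let $F_n$ be $M_n$ with the terms containing $\log x$ omitted. It is entire in $x$, and $M_n=F_n(1+\Nil_n\log x)$. In R we have $\Nil_n=0$. In NS,
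\[
\Nil_n=\sigma_1\Nil_{-n}\sigma_1=(-1)^{\nu-1}\frac{2(x/2)^{2n}}{\Gamma(\nu)^2}\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad n>0 .
\]
The Wronskian gives $\det F_n=1$. The power series of the Bessel functions give $F_n(0)=1$ and
\begin{equation}\label{wkb}
F_n(x)=1+\frac1n\begin{pmatrix}x^2/4&-x/2\\x/2&-x^2/4\end{pmatrix}+O\Big(\frac{|x|}{n^2}\Big),\qquad n\ne0,
\end{equation}
uniformly for complex $|x|\le1$, in both sectors and for both signs of $n$.

Let $F$ and $\Nil$ be the corresponding operators on $\K$. Then $F^{\pm1}$ are uniformly bounded for $|x|\le1$ and preserve the bilinear form. The operator $\Nil$ is antisymmetric for this form, maps $\K^-$ to $\K^+$, and kills $\K^+$.

We call $v(r)=F(mr)^{-1}u(r)$ the {\em reduced boundary value} of $w$. Across an annulus without branch points,
\begin{equation}\label{flow}
v(r')=\big(1+\log(r'/r)\Nil(mr')\big)(r'/r)^Dv(r).
\end{equation}
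The solutions in a disk which are regular (NS) or admissible (R) at the origin are those with $v\in\K^+$.

Let $\mathfrak A$ be the Banach algebra of operators $X=\sum f_j(g_j,\cdot)$ with $\sum\|f_j\|_{1/4}\|g_j\|_{1/4}<\infty$, normed by the infimum of these sums. For antisymmetric $X\in\mathfrak A$ put $\widehat X=\frac14\sum[\psi(f_j),\psi(g_j)]$. Then $[\widehat X,\psi(f)]=\psi(Xf)$. By Lemma \ref{fermi}, $\widehat X$ has norm at most $C\|X\|_{\mathfrak A}$ on $\F$ and in all the norms $\|\cdot\|_{\pm,s}$.

Put $Q(x)=-\widehat{\Nil(x)}$. This is a sum of products of two annihilation operators, is analytic in $x$, and vanishes at $x=0$. For $r'\le r$ define
\[
U(r,r')=(r'/r)^H\exp\big(\log(r'/r)Q(mr')\big).
\]
From (\ref{flow}) and $\lambda^{-H}Q(x)\lambda^H=Q(\lambda x)$ we get
\begin{equation}\label{U}
\psi(v(r))U=U\psi(v(r')),\qquad r'\partial_{r'}U=U\big(H+Q(mr')\big).
\end{equation}

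A spin changes the sector, so we must compare the two bases.

\begin{lemma}\label{nuclear}
Let $T(x)=F_\R(x)^{-1}F_\NS(x)$. Then $T(x)-1$ is analytic for $|x|<1$ with values in $\mathfrak A$, and its norm is $O(|x|)$.
\end{lemma}

\emph{Proof}. Since $F_\R^{-1}$ is bounded for $\|\cdot\|_{1/4}$, it suffices to consider $F_\NS-F_\R$. The remainders in (\ref{wkb}) lie in $\mathfrak A$ because $\sum|n|^{-2}|n|^{1/2}<\infty$, and so does the term $n=0$. What is left is a constant matrix times $d_\NS-d_\R$, where $d$ multiplies the $n$th coefficient by $1/n$, and by $0$ if $n=0$. The derivative of $(d_\NS-d_\R)f$ on $(0,2\pi)$ is constant. So this self-adjoint operator has its range in the span of $1$ and $\theta$, and it belongs to $\mathfrak A$. QED

Fix a small $x_0\le e^{-3}$. For $|x|\le x_0$ the operator $\log T(x)\in\mathfrak A$ is antisymmetric, since $T$ preserves the form. On $\F_\NS$ put $B(x)=\exp\widehat{\log T(x)}$, so that $B\psi(f)=\psi(Tf)B$. The function $\beta(x)=\langle\Omega_\R,\Sigma B(x)\Omega_\NS\rangle$ is analytic and $\beta(0)=1$. We may assume that it has no zeros. Define
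\[
S(x)=\beta^{-1}\Sigma B\ \mbox{ on }\F_\NS,\qquad S(x)=\beta B^{-1}\Sigma^*\ \mbox{ on }\F_\R .
\]
Let $S(x,\theta)$ be its conjugate by the unitary rotation through $\theta$, which commutes with $H$ and fixes the vacua. By Theorem \ref{spin}, $S(x,\theta)$ is analytic in $x$ and bounded in the norm $\tn\cdot$.

Suppose that $\|u\|_{1/4}<\infty$. Let $v_{in}$ be $F^{-1}u$ in the sector on which $S$ acts, and let $v_{out}$ be $F^{-1}u$ in the other sector. Then
\begin{equation}\label{inter}
\psi(v_{out})S(x)=S(x)\psi(v_{in}).
\end{equation}

\section{The Exterior Boundary Value Problem}

In this section and the next, $m>0$. Let $y$ be a finite set in $|z|>r$, and fix a sector. An {\em exterior solution} is a solution in $|z|>r$ which is branched and admissible at $y$, is square integrable near infinity, and has boundary value in that sector. By Stokes' theorem the bilinear form vanishes on any two exterior solutions.

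For each finite $g\in\K^-$ there is exactly one exterior solution with
\[
v(r)=g+Ag,\qquad Ag\in\K^+ .
\]
To construct it, take the solution in the punctured disk with $v(r)=g$, cut it off inside $|z|<r$, and correct it by solving the inhomogeneous equation. In the sector R the origin counts as a branch point. Uniqueness follows from uniqueness for the same equation. The operator $A=A_y(r)$ is antisymmetric.

Define $\Psi_y(r)$ to be the even linear functional on the finite vectors of $\F_\NS\oplus\F_\R$ such that, in each sector,
\[
\Psi_y(r)\psi(g+Ag)=0\quad\mbox{for all finite }g\in\K^-,
\]
and
\[
\Psi_y(r)\Omega_\NS=\tau(y),\qquad\Psi_y(r)\Omega_\R=r^{1/8}\tau(0,y).
\]
In each sector it is the usual Gaussian state. Its other components are the vacuum component times Pfaffian minors of $A$, and its norm is the vacuum component times $\det(1+A^*A)^{1/4}$. By (\ref{U}),
\[
\Psi_y(r')=\Psi_y(r)U(r,r'),\qquad r'<r .
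\]
Since $U$ is invertible on finite vectors, this also defines $\Psi_y(r)$ when $y$ touches the circle. For $y=\emptyset$ the exterior solutions are the $K$ Bessel functions, so
\begin{equation}\label{vac}
\Psi_\emptyset(r)=\langle\Omega_\NS|e^{Q(mr)\log(mr)}+r^{1/8}\tau(0)\langle\Omega_\R| .
\end{equation}

The next estimate does not depend on the number of spins. Its proof uses the square of a real solution, as in \cite{Sm,CHI}.

\begin{lemma}\label{apriori}
Suppose that $0<\delta\le1$, $mr\le1/e$, and $|y_j|\ge re^\delta$ for all $j$. Then $\|A_y(r)\|\le C\log(2/\delta)$, and
\begin{equation}\label{state}
\|\Psi_y(re^{-\delta})\|\le\exp\Big(C\delta^{-1}\sqrt{\log(2/\delta)}\Big)\big(\tau(y)+r^{1/8}\tau(0,y)\big).
\end{equation}
\end{lemma}

\emph{Proof}. The conjugation $*$ commutes with $A$, so we may take $g$ real. Let $(f,\bar f)$ be the exterior solution with $v(r)=g+Ag$. Let $(\tilde f,\bar{\tilde f})$ be the solution in the disk with $v(r)=Ag$. Put $\Phi=f^2$ outside the circle and $\Phi=\tilde f^2$ inside. This is a single valued integrable function.

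Away from the circle and the branch points, $\bar\partial\Phi=m|\Phi|\ge0$. At a branch point $c_0$ is real, by admissibility and reality. So $\Phi=c/(z-b)+O(1)$ there, with $c\ge0$. Thus
\[
\bar\partial\Phi=\mu+\mu',
\]
where $\mu$ is a {\em positive} measure and $\mu'$ comes from the jump across the circle. The total variation of $\mu'$ is at most $C\lambda$, where $\lambda=\|g\|(\|g\|+\|Ag\|)$.

Since $\int\bar\partial\Phi=0$, the mass of $\mu$ is also at most $C\lambda$. Now $\Phi$ is the convolution of $1/(\pi z)$ with $\mu+\mu'$. Integrating over the annulus $r<|z|<re^\delta$ gives
\[
\int_r^{re^\delta}\|u(s)\|^2\frac{ds}s\le C\lambda\sup_\zeta\int\frac{d^2z}{|z||z-\zeta|}\le C\lambda\,\delta\log(2/\delta).
\]
For each such $s$, (\ref{flow}) gives $\|Ag\|\le C\|u(s)\|+C\|g\|$. Therefore $\|Ag\|^2\le C\lambda\log(2/\delta)$, which is the first assertion.

The functional $\Psi_y(r)e^{-\delta H}$ is Gaussian with operator $e^{-\delta|D|}Ae^{-\delta|D|}$. Its singular values satisfy $s_j\le C\|A\|e^{-\delta j/2}$. Hence
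\[
\sum\log(1+s_j^2)\le4\sum s_j^{1/2}\le C\delta^{-1}\|A\|^{1/2}.
\]
The remaining factor $e^{-\delta Q}$ in $U$ is bounded. QED

We note two consequences for $mr\le x_0$ and $y$ strictly outside the circle. First, $\Psi_y(r)\in\F^+$, by the lemma at a slightly larger radius. Second, $\Psi_y(r)\psi(v)=0$ for every exterior solution with $v\in\K$. Indeed, such a $v$ pairs to zero with each $g+Ag$, so it lies in the graph of $A$.

\section{Inserting a Spin}

We first restate (\ref{smj}) as a formula for the whole state. For a solution $X$ we write $\psi(X)$ for $\psi$ of its reduced boundary value.

\begin{lemma}\label{vary}
Let $y$ lie in $|z|>r$, where $mr\le x_0$, and let $b\in y$. Suppose $X,Y$ have boundary values in $\K$ and satisfy the conditions for exterior solutions, except that at $b$ it is $X-w_{-1}$ and $Y-w_0$ that are admissible. Then, in each sector,
\[
\partial_b\Psi_y=\Psi_y\Big(\frac m2c_1(Y)-\frac{\pi m^2}4\psi(X)\psi(Y)\Big).
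\]
The same holds for $\bar\partial_b$, with $w_n^*,c_1^*$ in place of $w_n,c_1$ and the sign of the last term reversed.
\end{lemma}

\emph{Proof}. Such $X,Y$ exist, by cutting off $w_{-1},w_0$ near $b$ and correcting. On a small circle about $b$,
\[
(w_n,w_{-n})=-(w_n^*,w_{-n}^*)=\frac{2(-1)^n}{\pi m},
\]
and the other pairings vanish. Let $f$ be an exterior solution with coefficients $c_n$ at $b$. Stokes' theorem gives, on $|z|=r$,
\begin{equation}\label{pair}
(X,f)=\frac2{\pi m}c_1,\qquad(Y,f)=-\frac2{\pi m}c_0 .
\end{equation}

Now let $f$ correspond to a fixed finite $g$. It depends smoothly on $b$, as one sees by transporting the problem with a diffeomorphism that is a translation near $b$. We have $\partial w_n=\frac m2w_{n-1}$ and $\partial w_n^*=\frac m2w_{n+1}^*$. Hence $\partial_bf+\frac m2(c_0X+c_1Y)$ is an exterior solution. Differentiating $\Psi_y\psi(f)=0$ gives
\[
(\partial_b\Psi_y)\psi(f)=\tfrac m2\Psi_y\psi(c_0X+c_1Y).
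\]
By (\ref{pair}) and the anticommutation relations, the right side of the asserted formula satisfies the same equation. So the difference of the two sides is a multiple of $\Psi_y$.

To evaluate on $\Omega$, write $Y=Y_0+f'$. Here $Y_0$ is as in (\ref{smj}), with the origin included among the branch points in the sector R, and $f'$ is an exterior solution. Then $\psi(Y_0)\Omega=0$, so $\Psi_y\psi(X)\psi(Y)\Omega=(X,f')\Psi_y\Omega$. The right side of the formula therefore takes the value $\frac m2c_1(Y_0)\Psi_y\Omega$ on $\Omega$. By (\ref{smj}), so does the left side. The proof for $\bar\partial_b$ is the same. QED

\begin{theorem}\label{insert}
Let $y_0=re^{i\theta}$ with $mr\le x_0$, and let $y$ lie in $|z|>r$. Then
\[
\Psi_{y_0\cup y}(r)=r^{-1/8}\,\Psi_y(r)S(mr,\theta).
\]
\end{theorem}

\emph{Proof}. By rotation invariance we may take $\theta=0$. Fix the sector on which $S$ acts.

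We first show that the two sides are proportional. Consider a solution for $y_0\cup y$ with finite $g$ and with $c_0=0$ at $y_0$. It is H\"older continuous of order $\frac12$ near $y_0$, and vanishes there. In $|z|>r$ it is an exterior solution for $y$ in the other sector. By (\ref{inter}),
\[
\Psi_yS\,\psi(g+Ag)=\Psi_y\psi(v_{out})S=0 .
\]
The condition $c_0=0$ restricts $g$ to a subspace of codimension at most one. Every finite vector with two or more particles is a sum of vectors $\psi(g)\xi$ with $g$ in this subspace. By induction on the particle number, an even functional with the property just displayed is determined by its value on $\Omega$. Hence
\[
\Psi_y(r)S=\kappa\,\Psi_{y_0\cup y}(r)
\]
for a scalar $\kappa$, which is smooth in $y$.

Next we show that $\kappa$ does not depend on $y$. Some solution for $y_0\cup y$ with finite $g$ has $c_0\ne0$ at $y_0$. Otherwise, by (\ref{pair}), the solution $Y_0$ attached to $y_0$ would pair to zero with every $g+Ag$. It would then vanish near the origin, and so identically.

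Fix $b\in y$ and $r'<r$. By adding multiples of such a solution we can choose $X,Y$ in Lemma \ref{vary}, for $y_0\cup y$ and the radius $r'$, with $c_0=0$ at $y_0$. In $|z|>r$ the same $X,Y$ serve for $y$ and the radius $r$. By (\ref{inter}) and (\ref{U}), $\psi(X)\psi(Y)$ can be moved through $SU(r,r')$. So $\Psi_y(r)SU(r,r')$ and $\Psi_{y_0\cup y}(r')$ satisfy the same equation in $b$. Thus $\partial_b\kappa=0$, and likewise $\bar\partial_b\kappa=0$.

Now let the $k$ points of $y$ recede to infinity and from each other. Take a solution for $y=\emptyset$ and cut it off at half the distance to $y$. The source this creates is exponentially small, and so is the $L^2$ norm of the correction. Hence each matrix element of $A_y$ tends to that of $A_\emptyset$. Clustering and Lemma \ref{apriori} at a larger radius then give $\Psi_y(r)/\tau(0)^k\to\Psi_\emptyset(r)$ in $\F^+$. Evaluating on $\Omega$, we see that $\kappa$ has the same value as for $y=\emptyset$.

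It remains to compute $\kappa$ for $y=\emptyset$. In NS, (\ref{vac}) and the definition of $\beta$ give $r^{1/8}\tau(0)=\kappa\tau(y_0)$. So $\kappa=r^{1/8}$, as required. In R, use this result to insert a second spin at $r'=re^{-t}$. Since $Q=0$ in R,
\[
\kappa\,\tau(r,r')=r'^{-1/8}\,\frac{\beta(mr)}{\beta(mr')}\,\Psi_\emptyset(r)B(mr)^{-1}\Sigma^*e^{-tH}\Sigma B(mr')\Omega_\NS .
\]
As $t\downarrow0$ the left side is asymptotic to $\kappa(rt)^{-1/4}$, by (\ref{two}). The right side is asymptotic to $r^{-1/8}t^{-1/4}$, by part 3 of Theorem \ref{spin}. Again $\kappa=r^{1/8}$. QED

\section{The State in a Magnetic Field}

\begin{lemma}\label{ineq}
The series $Z(a|\eta)$ converge, and $G(a|\eta)$ is nondecreasing in $\eta$ and in $m$. For $m\le1$ the one point function satisfies $G(z|\eta)\le C(1+\sup\eta)$.
\end{lemma}

\emph{Proof}. Apply Newman's Gaussian inequality \cite{Ne} on the lattice, treating the plus boundary as one more spin. It bounds $\tau$ by the sum, over pairings of its arguments, of the products of two point functions. There is one factor $\tau(0)$ if the number of arguments is odd. So the $k$th term of $Z(a|\eta)$ is $O(C^k/\sqrt{k!})$, uniformly for bounded $m$.

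For distinct points $y_1,\dots,y_n$ and numbers $t_i\ge0$, the weight $\prod(1+t_i\sigma(y_i))$ is the scaling limit of the weight of a nonnegative lattice field at these points. By Griffiths' inequalities its normalized correlations increase with the $t_i$ and with $m$. By the GHS inequality \cite{GHS} its one point function at $z$ is at most $\tau(0)+\sum t_i(\tau(z,y_i)-\tau(0)^2)$.

Take the $y_i$ independent and uniform in a disk $\Lambda$ containing the support of $\eta$, and put $t_i=|\Lambda|\eta(y_i)/n$. As $n\to\infty$ the unnormalized correlations converge in mean to $Z(a|\eta)$. This follows from the law of large numbers for $U$-statistics and the bound above. The inequalities pass to the limit. We use the GHS bound at $m=1$, and monotonicity for smaller $m$. The case $m=0$ follows by dominated convergence. QED

Fix $\rho\le x_0/e$, and let $\Lambda$ be a bounded set containing the unit disk. Define
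\[
\phi_\Lambda=\frac1{Z(\emptyset|h1_\Lambda)}\sum_k\frac{h^k}{k!}\int_{(\Lambda\setminus\{|z|\le\rho\})^k}\Psi_y(\rho)\,dy .
\]

\begin{theorem}\label{outer}
For $0<m\le1$ and $0\le h\le1$ this sum of integrals converges absolutely in $\F$, and $\|\phi_\Lambda\|\le C$. The constant depends only on $\rho$.
\end{theorem}

\emph{Proof}. Let ${\cal A}$ be the annulus $\rho<|z|<e\rho$, and suppose that $y$ has $n$ points in ${\cal A}$. In the variable $\log|z|$ they leave an empty interval of length at least $3\delta$, where $\delta=1/(3n+3)$. Say that $j$ of them lie outside this gap and $l=n-j$ lie inside it. Let $y'$ consist of all points of $y$ outside the gap.

Apply (\ref{state}) to $y'$, using up a length $2\delta$ of the gap. Then insert the $l$ inner spins by Theorem \ref{insert}. We use the elementary bounds, with $s=0$ in the norms,
\begin{equation}\label{smooth}
\begin{array}{c}
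\|e^{-tH}\|_{\F^-\to\F^+}\le C(1+t^{-1/2}),\\[3pt]
\|e^{-tH}\|_{\F\to\F^+}=\|e^{-tH}\|_{\F^-\to\F}\le C(1+t^{-1/4}).
\end{array}
\end{equation}
The result is
\[
\|\Psi_y(\rho)\|\le e^{C(n+1)\sqrt{\log(n+2)}}\big(\tau(y')+\tau(0,y')\big)\prod_{i=1}^lt_i^{-1/2}.
\]
Here $t_i$ is the distance in $\log|z|$ from the $i$th inner spin to the next one inward, or to $\rho$. Since $\sum t_i\le1$, the integral over the ordered inner spins is at most $C^l/\sqrt{l!}$.

For the outer spins, let $\eta$ be $h$ times the indicator of $\Lambda\cap\{|z|\ge e\rho\}$. We drop the remaining constraints on $y'$. The sum over $y'$ is then at most the coefficient of $\lambda^j$ in
\[
Z(\emptyset|\eta+\lambda1_{\cal A})+Z(0|\eta+\lambda1_{\cal A}).
\]
The logarithmic derivative of the first term is $\int_{\cal A}G(z|\eta+\lambda1_{\cal A})\,d^2z$. By Lemma \ref{ineq}, the sum of the two terms is therefore at most $Z(\emptyset|h1_\Lambda)e^{C(1+\lambda^2)}$ for $\lambda\ge0$. All its Taylor coefficients are nonnegative. Taking $\lambda=\sqrt j$ bounds the $j$th one by $Z(\emptyset|h1_\Lambda)C^{j+1}/\sqrt{j!}$. Altogether,
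\[
\|\phi_\Lambda\|\le\sum_{j,l\ge0}\frac{e^{C(j+l+1)\sqrt{\log(j+l+2)}}}{\sqrt{j!\,l!}}<\infty .
\]
QED

\section{Convergence Results}

From now on we work in the even parts of the two Fock spaces. Put
\[
W(r)=hr^{15/8}\int_0^{2\pi}S(mr,\theta)\,d\theta-Q(mr).
\]
This is a power series in $mr$ and $hr^{15/8}$ without constant term, convergent in the norm $\tn\cdot$. Define the propagator
\begin{equation}\label{dyson}
\U(r,r')=\sum_k\int\Big(\frac{s_1}r\Big)^HW(s_1)\Big(\frac{s_2}{s_1}\Big)^H\cdots W(s_k)\Big(\frac{r'}{s_k}\Big)^H\prod_i\frac{ds_i}{s_i},
\end{equation}
where the integral is over $r>s_1>\dots>s_k>r'$.

We have $\tn{W(s)}\le Cs$, and the singularities in (\ref{smooth}) are integrable. So if $\rho$ is a small enough absolute constant and $r\le\rho$, the series converges geometrically and $\U$ obeys (\ref{smooth}) with $t=\log(r/r')$. This remains true for complex $m,h$ with $|m|,|h|\le2$. The vector $\U(r,0)\Omega_\NS\in\F^+$ is defined by the same series, because $H\Omega_\NS=0$.

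After a small translation, fixed once for each $a$, and a relabelling, we may assume that $a_j=r_je^{i\theta_j}$ with $0<r_1<\dots<r_N<1$. Put $S_j=r_j^{-1/8}S(mrr_j,\theta_j)$ and
\[
\xi(r)=\U(r,rr_N)S_N\,\U(rr_N,rr_{N-1})\cdots S_1\,\U(rr_1,0)\Omega_\NS .
\]
This depends analytically on $mr$ and $hr^{15/8}$, and on nothing else except $a$. Thus
\begin{equation}\label{inner}
\xi(r)=\sum_{j,k\ge0}(mr)^j(hr^{15/8})^k\xi_{jk}(a),
\end{equation}
with absolute convergence in $\F$ for $r\le\rho$. The vector $\xi_{jk}$ lies in NS if $N+k$ is even, and in R otherwise.

In the series for $Z(ra|h1_\Lambda)$, order the spins in $|z|<\rho$ by their moduli and apply Theorem \ref{insert} to each. By (\ref{U}), the terms in (\ref{dyson}) containing only $Q$ sum to $U$. We obtain, for $m>0$ and $r<\rho$,
\[
r^{N/8}G(ra|h1_\Lambda)=\phi_\Lambda\,\U(\rho,r)\,\xi(r).
\]
By Theorem \ref{outer}, $\phi_\Lambda$ has a weak limit point $\phi$ as $\Lambda\uparrow{\bf C}$. If $m=0$, we first take a weak limit point as $m\downarrow0$, using the norm continuity of $\U\xi$ in $m$. In all cases,
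\begin{equation}\label{rep}
r^{N/8}G(ra;m,h)=\phi\,\U(\rho,r)\,\xi(r),
\end{equation}
where $\phi$ does not depend on $N$ or $a$. It remains to expand $\U$.

\begin{theorem}\label{frob}
If $\rho$ is a small enough absolute constant, then for $t>0$,
\[
\U(\rho,\rho e^{-t})=\sum_{p\in\frac18{\bf N}}e^{-pt}\,\U_p(t).
\]
Each $\U_p$ is an operator valued polynomial of degree at most $p$, and $\|\U_p(t)\|\le Ce^{t/16}$.
\end{theorem}

\emph{Proof}. Write $W(\rho e^{-t})=\sum e^{-pt}W_p$, where $p\in\frac18{\bf N}$ and $p\ge1$. Then $\sum\langle p\rangle^{1/4}\tn{W_p}\le C\rho$. Let $R(\zeta)=(H-\zeta)^{-1}$. For ${\rm Re}\,\zeta<0$, (\ref{dyson}) shows that the Laplace transform $\widetilde\U(\zeta)=\int_0^\infty e^{\zeta t}\U(\rho,\rho e^{-t})\,dt$ is
\[
\sum_k\sum_{p_1,\dots,p_k}R(\zeta-p_1-\dots-p_k)W_{p_1}\cdots R(\zeta-p_k)W_{p_k}R(\zeta).
\]

Suppose that ${\rm dist}(\zeta,\frac18{\bf Z})\ge\frac1{16}$, and put $s={\rm Re}\,\zeta$. The spectrum of $H$ lies in $\frac18{\bf N}$. Hence $R(\zeta)$ has norm at most $C\langle{\rm Im}\,\zeta\rangle^{-1/2}$ from $\|\cdot\|_{-,s}$ to $\|\cdot\|_{+,s}$. Also $W_p$ has norm at most $C\langle p\rangle^{1/4}\tn{W_p}$ from $\|\cdot\|_{+,s}$ to $\|\cdot\|_{-,s-p}$. Neither constant depends on $s$. This is where part 1 of Theorem \ref{spin} is essential.

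For small $\rho$ the series therefore converges geometrically for all such $\zeta$, and
\begin{equation}\label{lap}
\|\widetilde\U(\zeta)\|\le C\langle{\rm Im}\,\zeta\rangle^{-1/2}.
\end{equation}
Thus $\widetilde\U$ is meromorphic in the plane, with poles in $\frac18{\bf N}$. Since every $p_i\ge1$, at most $p+1$ resolvents in any one term are singular at $\zeta=p$. So the pole there has order at most $p+1$.

Invert the transform along ${\rm Re}\,\zeta=-1$. By (\ref{lap}) we may bend this line to the boundary of the half strip ${\rm Re}\,\zeta>-1$, $|{\rm Im}\,\zeta|<1$. Close the contour by the segments ${\rm Re}\,\zeta=p+\frac1{16}$, whose contributions tend to zero as $p\to\infty$. We are left with the residues,
\[
e^{-pt}\U_p(t)=-\frac1{2\pi i}\oint_{|\zeta-p|=1/16}e^{-\zeta t}\,\widetilde\U(\zeta)\,d\zeta .
\]
The degree bound follows from the order of the pole, and the norm bound from (\ref{lap}). QED

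Part 1 of Theorem \ref{main} follows by multiplying this series and (\ref{inner}) in (\ref{rep}).

For part 2, write $\phi\,\U(\rho,r)=\sum r^p\phi_p(\log r)$ and $W(r)=\sum r^pW^{(p)}$. The series for $\widetilde\U$ shows that $\phi_p(L)\in\F^+$, and that
\[
\widetilde\U(\zeta)(H-\zeta)=1+\sum\widetilde\U(\zeta-p)W_p .
\]
Taking principal parts gives the Frobenius recursion
\begin{equation}\label{rec}
\phi_p'+\phi_p(p-H)=-\sum_{p'\ge1}\phi_{p-p'}W^{(p')}.
\end{equation}

Let $e_\alpha$ be an orthonormal eigenbasis of $H$, with eigenvalues $\Delta_\alpha$. If $\Delta_\alpha\ne p$, then (\ref{rec}) determines the polynomial $\phi_p(L)e_\alpha$. If $\Delta_\alpha=p$, it determines it up to a constant, which we name
\[
\langle O_\alpha\rangle=\phi_{\Delta_\alpha}(0)e_\alpha .
\]
Now $W^{(p)}$ is a sum of fixed operators times $m^jh^k$, with $j+\frac{15}8k=p$, and the sector changes exactly when $k=1$. By induction, $\phi_p$ is a sum of terms $\langle O_\alpha\rangle m^jh^k\phi_{\alpha jk}(L)$ with $\Delta_\alpha+j+\frac{15}8k=p$. Each $\phi_{\alpha jk}$ is independent of $(m,h)$, and it lies in the sector of $e_\alpha$ exactly when $k$ is even. Pairing with (\ref{inner}) proves part 2.

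\section{The Leading Terms and Odd Correlations}

It remains to prove part 3. The three lowest eigenvalues $0,\frac18,1$ of $H$ on the even states are simple. Their eigenvectors are $\Omega_\NS$, $\Omega_\R$ and a vector $e\in\F_\NS$. The cases $N=0$ and $N=1$ of (\ref{rep}) show that the first two constants $\langle O_\alpha\rangle$ are $1$ and $G(0;m,h)$.

By (\ref{rec}), $\phi_1(L)$ is $\langle O_e\rangle+c'mL$ times $\langle e|$, for an absolute constant $c'$. Since $Q=0$ in R, no logarithm occurs in $\phi_{9/8}$. By part 2, the first exponents are $0,1,2$ for even $N$, and $\frac18,\frac98$ for odd $N$. So we need only the components of $\xi_{00}(a)$ along the three eigenvectors.

Theorem \ref{insert} and (\ref{vac}) express $\tau(a;m)$ as a product of operators. As $m\to0$ it converges to $\tau(a;0)=\langle\Omega_\NS,\xi_{00}(a)\rangle$. Its derivatives in $a$ converge too, since each $S$ stands between smoothing factors or acts on the vacuum. For even $N$, Palmer's theorem (\ref{LP}) now gives $\tau(a;0)=c_N\Pi_0(a)^{1/2}$. Merging the two innermost points, by part 3 of Theorem \ref{spin}, gives $c_N=2^{-1/2}c_{N-2}$. Thus
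\begin{equation}\label{crit}
\tau(a;0)^2=2^{-N/2}\Pi_0(a).
\end{equation}

For the other two components we add distant spins to (\ref{crit}). We use $\Pi_q(ra)=r^{q^2-N/4}\Pi_q(a)$. For odd $N$ and one more spin at $b$,
\[
r^{N/8}\tau(ra,b;0)\sim r^{1/8}|b|^{-1/4}\sqrt{2^{-(N-1)/2}\Pi_{1/2}(a)} .
\]
The operator formula gives $r^{1/8}|b|^{-1/4}\langle\Omega_\R,\xi_{00}(a)\rangle$ for the same leading term. This proves the odd case.

For even $N$ and two more spins at $b,b'$, separate the terms of (\ref{crit}) according as the signs at $b$ and $b'$ are opposite or equal. One finds
\[
\frac{\tau(ra,b,b';0)}{\tau(ra;0)\,\tau(b,b';0)}=1+\frac r2\,\frac{\Pi_1(a)}{\Pi_0(a)}\,\frac{|b-b'|}{|bb'|}+O(r^2).
\]
In the operator formula the term of order $r$ comes from $e$ alone. Hence $\langle e,\xi_{00}(a)\rangle$ is an absolute constant times $\tau(a;0)\Pi_1(a)/\Pi_0(a)$.

This gives the form of $P_1$ stated in part 3. The function ${\cal E}$ is a constant multiple of $\langle O_e\rangle$, and $c(a)=\langle\Omega_\NS,\xi_{10}(a)\rangle/\tau(a;0)$. For $N=2$ we have $\Pi_1/\Pi_0=\frac12|a_1-a_2|$, so (\ref{two}) fixes the coefficient of $m\log r$. The proof of Theorem \ref{main} is complete.

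\end{document}
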